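# Almost injective spaces are close to injective spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** For small $\varepsilon$, every $(1+\varepsilon)$-injective Banach space is $(1+C\varepsilon)$-isomorphic to a 1-injective space. This settles the $P_\lambda$ problem for $\lambda$ near 1. We deduce that separable real $\mathcal L_{p,\lambda}$ spaces with $\lambda$ near 1 are isomorphic to $L_p$-spaces. We also prove an operator space version and extend Kitaev's factorization of almost idempotent channels to arbitrary Hilbert spaces.

## 1. Introduction

A Banach space $X$ is *$\lambda$-injective* (a $P_\lambda$ space) if every operator $u$ into $X$ extends to any superspace of its domain with norm at most $\lambda\|u\|$. For operator spaces one uses completely bounded (cb) norms, and "injective" means 1-injective.

By theorems of Goodner, Nachbin, Kelley and Hasumi, the 1-injective Banach spaces are the spaces $C(\Omega)$ with $\Omega$ compact and extremally disconnected. The $P_\lambda$ problem asks whether every $P_\lambda$ space is isomorphic to one of these [2, §1.6.1].

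A space is $\mathcal L_{p,\lambda}$ if each finite-dimensional subspace lies in one whose Banach–Mazur distance $d$ to some $\ell_p^n$ is at most $\lambda$.

### Previous results

The best results I know near $\lambda=1$ are the following.

* A Banach space that is $(1+\varepsilon)$-injective for *every* $\varepsilon>0$ is 1-injective. This is due to Lindenstrauss [16] for real scalars and to Kania and Lewicki [12] for complex scalars.
* A space *already of the form* $C(\Omega)$ is 1-injective if it is $\lambda$-injective for some $\lambda<2$ (Amir; Isbell and Semadeni [10]).
* *Finite-dimensional* $P_{1+\varepsilon}$ spaces are close to $\ell_\infty^n$, uniformly in $n$ (Zippin [23]). A bound linear in $\varepsilon$, for real finite-dimensional spaces, was recently obtained in [24].
* Zippin [22] and Dor [7] treated $\mathcal L_{p,\lambda}$ subspaces of $\ell_p$. Alspach [1] records as open whether an $\mathcal L_{p,\lambda}$ subspace of $L_p$ with $\lambda$ near 1 must be isomorphic to some $L_p(\nu)$. He shows that the cases $p\ne2$ are equivalent.
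* Kitaev [13] proved Theorem C below for finite-dimensional $H$. Li, Lin and Ragone [15] showed that one cannot ask instead for a nearby idempotent channel with a dimension-free bound.

### New results

**Theorem A.** There are absolute constants $\varepsilon_0,C>0$ such that (a) and (b) hold for $0<\varepsilon\le\varepsilon_0$, over $\mathbb R$ or $\mathbb C$.

(a) If $X$ is a $(1+\varepsilon)$-injective Banach space, then $d(X,C(\Omega))\le1+C\varepsilon$ for some extremally disconnected compact $\Omega$.

(b) If $E^*$ is $(1+\varepsilon)$-injective, then $d(E,L_1(\nu))\le1+C\varepsilon$ for some measure $\nu$. This covers all $\mathcal L_{1,1+\varepsilon}$ spaces and all $(1+\varepsilon)$-complemented subspaces of $L_1$-spaces.

(c) For $1<p<\infty$ and $\delta>0$ there is $\varepsilon>0$ such that every separable real $\mathcal L_{p,1+\varepsilon}$ space is $(1+\delta)$-isomorphic to some $L_p(\nu)$.

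**Theorem B.** For every $\delta>0$ there is $\varepsilon>0$ such that every $(1+\varepsilon)$-injective operator space is completely $(1+\delta)$-isomorphic to an injective operator space.

**Theorem C.** There are absolute constants $\eta_0,C>0$ with the following property. Let $H$ be any Hilbert space and let $\Phi:B(H)\to B(H)$ be unital and completely positive (ucp), with $\|\Phi^2-\Phi\|_{cb}\le\eta\le\eta_0$. Then there are an injective C\*-algebra $B$ and ucp maps $\Delta:B\to B(H)$ and $\Upsilon:B(H)\to B$ with
$$\|\Delta\Upsilon-\Phi\|_{cb}\le C\eta,\qquad \|\Upsilon\Delta-\mathrm{id}_B\|_{cb}\le C\eta .$$
If $\Phi$ is normal, then $B$ is a von Neumann algebra and $\Delta,\Upsilon$ can be chosen normal.

The order $\varepsilon$ in A(a) is optimal, because $d(X,C(\Omega))$ is at least the injectivity constant of $X$. The $P_\lambda$ problem for large $\lambda$ is not settled here.

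### Method

Section 4 is in the spirit of Exel's *Interactions* [8]. Exel is given a pair of positive maps and wants a ternary ring of operators (TRO), that is, a closed space of operators stable under $xy^*z$. He recovers it as a Hilbert bimodule: he first finds its two coefficient algebras from two conditional expectations, and then passes to the linking algebra.

In our setting the identities hold only approximately. Section 4 starts from the pair of positive maps attached to a projection and constructs two approximate expectations. These cut out an approximate linking algebra, which Section 3 makes exact. No theorem of [8] is needed.

Section 3 uses a Newton scheme that Kitaev considered and set aside for lack of a dimension-free cohomological estimate [13, §2]. Proposition 5 supplies that estimate.

## 2. Preliminaries

A *contraction over $X$* is a finite rectangular matrix over $X$ of norm at most 1. We pad matrices with zeros when needed. Linear maps act entrywise. Multilinear maps are amplified by the rule of matrix multiplication, which defines their cb norms. The symbol $O(t)$ denotes a term of norm at most an absolute constant times $t$. Error parameters are always assumed sufficiently small.

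If $\|R\|\le2$ and $\|R^2-R\|\le\eta$ in a Banach algebra, the *Riesz idempotent* of $R$ is
$$\tfrac12\big(1+(2R-1)(1+4(R^2-R))^{-1/2}\big)=R+O(\eta).$$

We use the following known results.

**(T1)** [18, Ch. 8] A complete contraction from a unital C\*-algebra to $B(H)$ has the form $V^*\pi(\cdot)W$, with $\pi$ a unital representation and $V,W$ isometries. It is also the $(1,2)$ entry of a corner-preserving ucp map on $2\times2$ matrices. A hermitian cb map $u$ into an injective C\*-algebra equals $u_+-u_-$, with $u_\pm$ completely positive and $\|u_++u_-\|\le\|u\|_{cb}$.

**(T2)** (Wittstock; [3, §3.6]) Let a unital C\*-algebra $A$ act unitally on $K$. A cb $A$-bimodule map from a sub-bimodule of an operator $A$-bimodule into $B(K)$ extends to a bimodule map with the same cb norm.

**(T3)** (Choi–Effros [4]) The range $X$ of an idempotent ucp map $\Phi$ is a C\*-algebra under the product $\Phi(xy)$, with unchanged matrix norms. The map $\Phi:C^*(X)\to X$ is a \*-homomorphism.

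**(T4)** (Youngson [21]; see [3, §4.4]) Let $P$ be a completely contractive projection on a C\*-algebra. Its range, with the product $P(xy^*z)$, is completely isometrically isomorphic to a TRO. For $x,y$ in the range and any $a$,
$$P(ax^*y)=P(P(a)x^*y),\qquad P(xy^*a)=P(xy^*P(a)).$$
Surjective complete isometries between TROs preserve the ternary product.

**(T5)** (Christensen [5]) For a unital C\*-algebra $A\subset B(K)$ and $t\in B(K)$, the distance from $t$ to $A'$ is at most the cb norm of $a\mapsto ta-at$ on $A$.

**(T6)** (Pták [19]) If all self-adjoint elements of a unital Banach \*-algebra have real spectrum, then $r(x^*x)^{1/2}$ is a C\*-seminorm. Here $r$ is the spectral radius.

**(T7)** [3, §1.5] The space of cb bilinear maps $X\times X\to B(K)$ is isometrically the dual of $\overline K_r\otimes_hX\otimes_hX\otimes_hK_c$.

**Lemma 1.** A unital C\*-algebra $B$ that is a $(1+\gamma)$-injective operator space, with $\gamma$ below an absolute constant, is injective.

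*Proof.* Let $I\subset B(K)$ be Hamana's injective envelope of $B$. The only ucp map $I\to I$ fixing $B$ is the identity [18, Ch. 15].

Take a projection $Q:I\to B$ with $\lambda=\|Q\|_{cb}\le1+\gamma$, and write $Q=\lambda V^*\pi(\cdot)W$ by (T1). For a unitary $u\in M_k(B)$,
$$\|\pi(u)W-Vu\|^2=2-2/\lambda\le2\gamma .$$
Hence $V=W+O(\sqrt\gamma)$. By the Russo–Dye theorem, $\pi(b)W-Wb=O(\sqrt\gamma)$ for all contractions $b$ over $B$.

Applying (T5) to $\pi\oplus\mathrm{id}$ gives an exact $B$-intertwiner within $O(\sqrt\gamma)$ of $W$. Its polar part $W_1$ is an intertwining isometry with the same estimate. Let $E:B(K)\to I$ be a ucp projection. The ucp map $E(W_1^*\pi(\cdot)W_1)$ fixes $B$, so it is the identity. Therefore $\|Q-\mathrm{id}_I\|<1$, and $B=I$. ∎

**Lemma 2.** Let $B$ be a unital C\*-algebra. Let $Q:B^{**}\to B$ be a projection with $\|Q\|_{cb}\le2$ and weak\*-closed kernel $J$. Suppose $\|Q(ajb)\|\le\gamma$ for all contractions $a,b$ over $B$ and $j$ over $J$. Then there is a central projection $z\in B^{**}$ such that $\sigma(b)=(1-z)b$ is a \*-isomorphism of $B$ onto $(1-z)B^{**}$, and $\|Q\sigma-\mathrm{id}\|_{cb}=O(\gamma)$.

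*Proof.* Distance to $M_k(J)$ is weak\* lower semicontinuous. So $\operatorname{dist}(ajb,M_k(J))\le\gamma$ also for contractions $a,b$ over $B^{**}$.

For a square contraction $j$ over $J$, put $q_j=1_{[1/2,1]}(|j|)$. Then $q_j=g_jj$ with $\|g_j\|\le2$. Let $z$ be the supremum of the central supports of all the $q_j$.

By a maximality argument, $z=\sum_iv_i^*q_{j_i}v_i$ for some columns $v_i$ with $\sum_iv_i^*v_i=z$. Each finite partial sum has the form $a(\bigoplus j_i)b$ with $\|a\|\le2$ and $\|b\|\le1$. Hence $\operatorname{dist}(z,J)\le2\gamma$, and so $Q(zw)=O(\gamma)$ for contractions $w$ over $B^{**}$.

The definition of $z$ gives $\|(1-z)j'\|\le\|j'\|/2$ for every matrix $j'$ over $J$. Thus $\|j'\|=\|zj'\|$. Given a contraction $j$ over $J$, choose $j'$ within $\gamma$ of $(1-z)j$. Then $\|j'\|\le\gamma$, so $\|(1-z)j\|\le2\gamma$.

For $b$ over $B$ and $w$ over $(1-z)B^{**}$ we have
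$$b-Q\sigma b=Q(zb),\qquad w-\sigma Qw=(1-z)(w-Qw).$$
So both compositions are $O(\gamma)$-close to the identity, and $\sigma$ is bijective. ∎

## 3. Making an approximate algebra exact

Let $\Phi$ be as in Theorem C and let $P$ be its Riesz idempotent. It is unital and hermitian. Put $X=P(B(H))$ and $x\star y=P(xy)$. Fix a Stinespring dilation $\Phi=V^*\pi(\cdot)V$ on a Hilbert space $K$.

**Lemma 3.** For contractions $x,y,z$ over $X$ and $b$ over $B(K)$:

(a) $P(V^*\pi(x)bV)=x\star P(V^*bV)+O(\sqrt\eta)$, and symmetrically on the right.

(b) $(x\star y)\star z=x\star(y\star z)+O(\eta)$.

Part (b) is due to Kitaev [13]. We include a proof.

*Proof.* Put $D_a=\pi(a)V-Va$. For $e$ over $B(H,K)$ put $N(e)=\|\Phi(e^*e)\|^{1/2}$. This is a seminorm, and $\|\Phi(e^*f)\|\le N(e)N(f)$. Since $D_x^*D_x=\Phi(x^*x)-x^*x+O(\eta)$, we have $N(D_x)=O(\sqrt\eta)$.

As $V^*\pi(x)-xV^*=D_{x^*}^*$, it follows that
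$$\Phi(V^*\pi(x)bV)=\Phi(xV^*bV)+O(\sqrt\eta).$$
The case $b=\pi(a)$ reads $\Phi(xa)=\Phi(x\Phi(a))+O(\sqrt\eta)$. Combining the two with $a=V^*bV$ gives (a).

For (b), let $c=D_x^*D_x$. From $\pi(y)V=Vy+D_y$ we get
$$\Phi(y^*cy)\le2y^*\Phi(c)y+2\|c\|D_y^*D_y .$$
Applying $\Phi$ gives $N(D_xy)=O(\sqrt\eta)$. Since $D_{xy}=\pi(x)D_y+D_xy$, also $N(D_{xy})=O(\sqrt\eta)$. Now apply $\Phi$ to the identity
$$\Phi(ab)-\Phi(a)\Phi(b)=D_{a^*}^*(1-VV^*)D_b$$
for $(a,b)=(xy,z)$ and $(a,b)=(x,yz)$. It shows that both products in (b) equal $\Phi(xyz)+O(\eta)$. ∎

Write $\partial$ for the Hochschild coboundary. Given a subalgebra $R$, call a multilinear map *$R$-modular* if it is left $R$-linear in its first variable, right $R$-linear in its last, and $R$-balanced between adjacent variables. The next lemma is a relative form of the vanishing theorem of Christensen, Effros and Sinclair [6].

**Lemma 4.** Let $R\subset A$ be a unital inclusion of C\*-algebras and $\rho:A\to B(K_0)$ a unital representation. Let $\varphi:A^3\to A$ be a completely contractive $R$-modular cocycle. Then $\rho\varphi=\partial\chi$ for some completely contractive $R$-modular $\chi:A^2\to B(K_0)$.

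*Proof.* Let $F_j$ be the $j$-fold Haagerup tensor power of $A$ over $R$. The bar differential $d$ is an $A$-bimodule map, and $d(1\otimes v)=v-1\otimes dv$.

Define a completely contractive bimodule map on $F_5$ by
$$\hat\varphi(a_0\otimes\cdots\otimes a_4)=\rho\big(a_0\varphi(a_1,a_2,a_3)a_4\big).$$
The cocycle identity says that $\hat\varphi d=0$. So the complete contraction $u(w)=\hat\varphi(1\otimes w)$ on $F_4$ satisfies $ud=\hat\varphi$. In particular, $u$ is a bimodule map on $dF_5$.

By (T2), this restriction extends to a completely contractive bimodule map $U$ on $F_4$. Put $\chi(a,b)=U(1\otimes a\otimes b\otimes1)$. Then $\chi$ is $R$-modular, and
$$\partial\chi(a,b,c)=Ud(1\otimes a\otimes b\otimes c\otimes1)=\rho\varphi(a,b,c).\qquad∎$$

For cochains on $X$, define $\partial$ by the usual formula with the product $\star$.

**Proposition 5.** There is an absolute $\gamma>0$ with the following property. Suppose $\eta\le\gamma$, and $\varphi:X^3\to X$ satisfies $\|\varphi\|_{cb}\le1$ and $\|\partial\varphi\|_{cb}\le\gamma$. Then there is $\psi:X^2\to X$ with $\|\psi\|_{cb}\le2$ and $\|\partial\psi-\varphi\|_{cb}\le1/4$.

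*Proof.* Let $\mathcal C$ be the set of completely contractive bilinear maps $X^2\to B(K)$. For $\chi\in\mathcal C$ put
$$L\chi(x,y,z)=V^*\big[\pi(x)\chi(y,z)-\chi(x\star y,z)+\chi(x,y\star z)-\chi(x,y)\pi(z)\big]V .$$
It suffices to find $\chi\in\mathcal C$ with $\|L\chi-\varphi\|_{cb}\le1/8$. Indeed, by Lemma 3(a), $\psi=P(V^*\chi V)$ satisfies $\partial\psi=PL\chi+O(\sqrt\eta)$.

*Step 1: failure is witnessed by a single test.* Suppose no such $\chi$ exists. Consider the functions
$$\chi\mapsto\operatorname{Re}\langle(\varphi-L\chi)(x,y,z)\xi,\zeta\rangle,$$
where $k$ is arbitrary and $x,y,z\in M_k(X)$ and $\xi,\zeta\in H^k$ have norm at most 1. They are affine and continuous on $\mathcal C$, which is compact in the point-weak operator topology. Taking direct sums shows that they form a convex family. By the minimax theorem, one of them is at least $1/8$ on all of $\mathcal C$.

For this test, $\langle L\chi(x,y,z)\xi,\zeta\rangle=\sum_{i=1}^4\langle\chi(a_i,b_i)\xi_i,\zeta_i\rangle$, where the quadruples $(\zeta_i,a_i,b_i,\xi_i)$ are
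$$(\pi(x)^*V\zeta,\,y,\,z,\,V\xi),\qquad(-V\zeta,\,x\star y,\,z,\,V\xi),$$
$$(V\zeta,\,x,\,y\star z,\,V\xi),\qquad(-V\zeta,\,x,\,y,\,\pi(z)V\xi).$$
Write $\odot$ for matrix multiplication with entries multiplied by $\otimes$. Put $w=\sum_{i=1}^4\zeta_i^*\odot a_i\odot b_i\odot\xi_i$. By (T7),
$$\operatorname{Re}\langle\varphi(x,y,z)\xi,\zeta\rangle\ge\tfrac18+\|w\|_h .$$
By the definition of the Haagerup norm, $-w=\zeta_0^*\odot a_0\odot b_0\odot\xi_0$, where $\zeta_0,a_0,b_0$ have norm at most 1 and
$$\operatorname{Re}\langle\varphi(x,y,z)\xi,\zeta\rangle\ge\tfrac1{16}+\|\xi_0\|.\tag{1}$$
Enlarge $k$ so that all these matrices and vectors have size $k$.

*Step 2: the tensor identity is witnessed by scalar projections.* If $u\odot v=0$, there is a scalar projection $e$ with $ue=0$ and $ev=v$. To see this, project onto the span of the ranges of the scalar matrices $g(v)$, where $g$ runs over linear functionals.

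Put $\mathbf a=\bigoplus_{i=0}^4a_i$ and $\mathbf b=\bigoplus_{i=0}^4b_i$, and stack the vectors into $\boldsymbol\xi$ and $\boldsymbol\zeta$. Then $\boldsymbol\zeta^*\odot\mathbf a\odot\mathbf b\odot\boldsymbol\xi=0$. Applying the observation three times, from right to left, gives projections $e_1,e_2,e_3\in M_{5k}$ with
$$e_3\boldsymbol\xi=\boldsymbol\xi,\quad e_2\mathbf be_3=\mathbf be_3,\quad e_1\mathbf ae_2=\mathbf ae_2,\quad e_1\boldsymbol\zeta=0.\tag{2}$$

*Step 3: pass to an ultraproduct.* If no $\gamma$ works, we obtain such data for a sequence $\gamma_n\to0$, with sizes $k_n$. All the data are uniformly bounded. Take ultraproducts of the $k_n$-th amplifications along a free ultrafilter, keeping the same letters.

Now $\Phi$ is idempotent. By (T3), its range $A=\prod_{\mathcal U}M_{k_n}(X_n)$ is a C\*-algebra under $\star$. It contains $R=\prod_{\mathcal U}M_{k_n}$ unitally. The map $\varphi$ is a completely contractive cocycle on $A$. It is $R$-modular because it comes from amplifications.

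Let $K_0$ be the closed span of $\pi(C^*(A))\operatorname{ran}V$. The kernel of the homomorphism $\Phi|_{C^*(A)}$ annihilates $K_0$. Indeed, for $j$ in this kernel and $c\in C^*(A)$,
$$V^*\pi(c^*j^*jc)V=\Phi(c^*j^*jc)=0.$$
So $\rho(x)=\pi(x)|_{K_0}$ is a unital representation of $(A,\star)$, and $V^*\rho(x)V=x$.

Take $\chi$ from Lemma 4 and extend its values by zero on $K_0^\perp$. It remains $R$-modular, and $L\chi=\varphi$. By (2),
$$\langle\chi(\mathbf a,\mathbf b)\boldsymbol\xi,\boldsymbol\zeta\rangle=\langle\chi(\mathbf ae_2,\mathbf be_3)\boldsymbol\xi,\boldsymbol\zeta\rangle=\langle e_1\chi(\mathbf ae_2,\mathbf be_3)\boldsymbol\xi,\boldsymbol\zeta\rangle=0 .$$
Therefore $|\langle\varphi(x,y,z)\xi,\zeta\rangle|=|\langle\chi(a_0,b_0)\xi_0,\zeta_0\rangle|\le\|\xi_0\|$. This contradicts (1). ∎

**Proposition 6.** There is a product $\mu$ on $X$ with $\|\mu-\star\|_{cb}=O(\eta)$ that makes $X$, with its given involution and a new norm, an injective C\*-algebra $B$. The identity map $T:B\to X$ satisfies $\|T^{\pm1}\|_{cb}\le1+O(\eta)$. If $\theta$ is a finite-order \*-automorphism of $B(H)$ commuting with $\Phi$, then $\mu$ can be chosen $\theta$-equivariant.

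*Proof. Associativity.* For a bilinear map $\mu$, let $a_\mu(x,y,z)=\mu(\mu(x,y),z)-\mu(x,\mu(y,z))$. Let $\partial_\mu$ be the coboundary formed with $\mu$. Direct expansion gives
$$\partial_\mu a_\mu=0,\qquad a_{\mu+\psi}=a_\mu-\partial_\mu\psi+a_\psi .$$
By Lemma 3(b), $\alpha_0=\|a_\star\|_{cb}=O(\eta)$.

Suppose $\|\mu-\star\|_{cb}\le4\alpha_0$ and $0<\alpha=\|a_\mu\|_{cb}\le\alpha_0$. Then $\|\partial a_\mu\|_{cb}\le20\alpha_0\alpha$. Proposition 5, applied to $a_\mu/\alpha$, gives $\psi$ with $\|\psi\|_{cb}\le2\alpha$ and $\|\partial\psi-a_\mu\|_{cb}\le\alpha/4$. Hence
$$\|a_{\mu+\psi}\|_{cb}\le\alpha/4+32\alpha_0\alpha+8\alpha^2\le\alpha/2 .$$
Iterate, starting from $\star$. The corrections have total norm at most $4\alpha_0$, and the limit $\mu$ is associative.

*Symmetries.* Put $f^\dagger(x_1,\dots,x_n)=f(x_n^*,\dots,x_1^*)^*$. This operation preserves cb norms. We have $(\partial\psi)^\dagger=-\partial(\psi^\dagger)$, and $a_\mu^\dagger=-a_\mu$ when $\mu^\dagger=\mu$. So at each step we may replace $\psi$ by $(\psi+\psi^\dagger)/2$ and then average over the powers of $\theta$. The limit is then a $\theta$-equivariant \*-algebra structure.

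*The norm.* Left and right $\mu$-multiplication by $1$ are $O(\eta)$-close to the identity, hence bijective. So the algebra has a unit $e=1+O(\eta)$.

The Schwarz inequality for $\Phi$ gives $\beta=O(\eta)$ such that, on every $M_k(X)$,
$$\|\mu(x,y)\|\le(1+\beta)\|x\|\|y\|,\qquad\|\mu(x^*,x)\|\ge(1-\beta)\|x\|^2 .$$
Let $h=h^*$. The second inequality bounds $\exp_\mu(ith)$ uniformly in $t\in\mathbb R$, so $h$ has real spectrum. Repeated squaring gives $(1-\beta)\|h\|\le r(h)\le(1+\beta)\|h\|$.

By (T6), $r(\mu(x^*,x))^{1/2}$ is a C\*-norm on $M_k(X)$ lying between $(1-\beta)\|x\|$ and $(1+\beta)\|x\|$. Uniqueness of C\*-norms gives the cb estimates for $T$. Finally, $B$ is $(1+O(\eta))$-injective, so it is injective by Lemma 1. ∎

**Proof of Theorem C.** The maps $T:B\to B(H)$ and $T^{-1}P:B(H)\to B$ compose to $P$ and to $\mathrm{id}_B$. Each is a hermitian map $u$ into an injective C\*-algebra, with $\|u\|_{cb}\le1+O(\eta)$ and $u(1)=1+O(\eta)$.

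In the decomposition (T1), $0\le2u_-(1)\le\|u\|_{cb}-u(1)$. Thus $\|u-u_+\|_{cb}=O(\eta)$. Conjugating $u_+$ by $u_+(1)^{-1/2}$ gives $\Delta$ and $\Upsilon$.

Now let $\Phi$ be normal. Then $P$ is normal, $X$ is weak\*-closed, and $\star$ is separately weak\*-continuous. The weak\*-continuous extension $\tilde T:B^{**}\to X$ of $T$ therefore satisfies $\tilde T(ab)=\tilde Ta\star\tilde Tb+O(\eta)$ for contractions. So Lemma 2 applies to $Q=T^{-1}\tilde T$ with $\gamma=O(\eta)$.

Hence $B$ is a von Neumann algebra, and $\tilde T\sigma$ is a weak\*-homeomorphism onto $X$ within $O(\eta)$ of $T$ in cb norm. Repeat the argument with $\tilde T\sigma$ in place of $T$, replacing each $u_+$ by its normal part. This does not increase the cb distance to the normal map $u$. ∎

## 4. Recovering the coefficient algebras

Let $0\neq X\subset B(H)$ be $(1+\varepsilon)$-injective. Take a projection $P$ onto $X$ with $\lambda=\|P\|_{cb}\le1+\varepsilon$.

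From now on, $o(1)$ denotes a term bounded by a function of $\varepsilon$ alone that tends to $0$ with $\varepsilon$. We write $a\approx b$ for $a-b=o(1)$. In particular, these bounds are uniform in the matrix sizes.

If $\varepsilon_n\to0$, an ultraproduct of arbitrary amplifications of such projections is a completely contractive projection. So (T4) gives
$$P(ax^*y)\approx P(P(a)x^*y),\qquad P(xy^*a)\approx P(xy^*P(a))\tag{3}$$
for contractions $x,y$ over $X$ and $a$ over $B(H)$.

The main difficulty is to find approximate units whose error does not grow with the number or size of the matrices they must fix.

**Lemma 7.** For every finite set $F$ of contractions over $X$, there are a contractive row $r$ and a contractive column $c$ over $X$ with
$$P(rr^*x)\approx x\approx P(xc^*c)\qquad(x\in F).$$
Here $rr^*,c^*c\in B(H)$ act entrywise, and the errors do not depend on $F$.

*Proof.* By symmetry it suffices to find $r$. Assume $F\subset M_k(X)$. For a contraction $b\in M_{k,l}(X)$, with $l$ arbitrary, define $S_b$ on $M_k(X)$ by $S_bx=P((1-bb^*)x)$. Then $\|S_b\|\le\lambda$. Put
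$$e(N)=\sup_{x_1,\dots,x_N}\ \inf_b\ \max_i\|S_bx_i\|,$$
where the $x_i$ run over the unit ball of $M_k(X)$.

Two facts hold for contractions in a TRO. First, $b=x(x^*x+1/100)^{-1/2}$ is a contraction with $\|(1-bb^*)x\|\le1/20$. Second, given $b_1$ and $b_2$, the element
$$b=\big(b_1(2-b_1^*b_1)^{1/2},\ \ (1-b_1b_1^*)b_2\big)$$
satisfies $1-bb^*=(1-b_1b_1^*)(1-b_2b_2^*)(1-b_1b_1^*)$, and so is a contraction.

Apply these facts in the ultraproduct TRO. We get $e(1)\le1/10$ for small $\varepsilon$. We also get $0<\kappa=o(1)$ such that, for all $b_1,b_2$, some contraction $b$ satisfies
$$\|S_b-S_{b_1}S_{b_2}S_{b_1}\|\le\kappa .$$
Both conclusions are uniform in the matrix sizes.

It follows that
$$e(2N)\le\lambda^2e(N)+\kappa,\qquad e(N)\le\lambda e(N)^2+\kappa .$$
For the first inequality, choose $b_1$ for the first $N$ elements, and $b_2$ for the images of the other $N$ under $S_{b_1}$. For the second, choose $b_1$ for all the elements, and $b_2$ for their rescaled images under $S_{b_1}$.

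Assume $\lambda^2\le2$ and $\kappa\le1/20$. If $e(N)\le1/10$, the first inequality gives $e(2N)\le1/4$. The second then improves this to $e(2N)\le2\kappa\le1/10$. By induction and monotonicity, $e(N)\le2\kappa$ for all $N$.

Let $G$ be the finite group of signed permutation matrices in $M_k$. Choose $b$ with $\|S_b(gx)\|\le3\kappa$ for all $g\in G$ and $x\in F$. The average of $g^*bb^*g$ over $G$ is $1_k\otimes rr^*$, where $r$ is the row with entries $k^{-1/2}b_{ij}$. So $\|r\|\le1$. Averaging $g^*S_b(gx)$ gives $\|x-P(rr^*x)\|\le3\kappa$. ∎

**Lemma 8.** Let $\Theta=(\Theta_{ij})$ be a corner-preserving completely positive contraction on $M_2(B(H))$ with $\|\Theta_{12}-P\|_{cb}=o(1)$. There is a map $\Psi$ with the same properties such that, for contractions $a$ over $B(H)$ and $x$ over $X$,
$$\Psi_{11}(ax^*)\approx\Psi_{11}(P(a)x^*),\qquad\Psi_{22}(x^*a)\approx\Psi_{22}(x^*P(a)).\tag{4}$$
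Moreover,
$$P(\Theta_{11}(a)x)\approx P(ax),\qquad P(x\Theta_{22}(a))\approx P(xa).\tag{5}$$

*Proof.* Let $0<\gamma=o(1)$ bound $\|\Theta_{12}-P\|_{cb}$. Put $N=\lceil\gamma^{-1/2}\rceil$ and $\Psi=N^{-1}\sum_{j=1}^N\Theta^j$. By induction $\|\Theta_{12}^j-P\|_{cb}\le j\lambda\gamma$, so $\Psi_{12}\approx P$. Also $\|\Psi\Theta-\Psi\|_{cb}\le2/N$.

Write $\Theta=V^*\pi(\cdot)V$ with $\|V\|\le1$. Let $y$ be $x$ placed in the $(1,2)$ corner, or $x^*$ placed in the $(2,1)$ corner. Then $D=\pi(y)V-Vy$ satisfies
$$D^*D\le\Theta(y^*y)-y^*y+2\gamma,$$
so $\Psi(D^*D)\approx0$.

For a contraction $w$ over $M_2(B(H))$ we have $\Theta(wy)-\Theta(w)y=V^*\pi(w)D$. The Schwarz inequality for $\Psi$ now gives $\Psi(wy)\approx\Psi(\Theta(w)y)$. Taking adjoints gives $\Psi(yw)\approx\Psi(y\Theta(w))$. Formulas (4) and (5) are corners of these two relations. ∎

**Proposition 9.** There is a corner-preserving completely positive contraction $E$ on $M_2(B(H))$ with $\|E_{12}-P\|_{cb}=o(1)$ and $\|E^2-E\|_{cb}=o(1)$.

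The maps $E_{11}$ and $E_{22}$ play the role of Exel's two conditional expectations.

*Proof.* By (T1), choose $\Theta$ with $\Theta_{12}=P/\lambda$, and take $\Psi$ from Lemma 8. For each finite set $F$, take $r,c$ from Lemma 7 and put $h_F=\operatorname{diag}(rr^*,c^*c)$. Define
$$E(w)=\text{weak*-}\lim_F\Psi(h_Fwh_F)$$
along an ultrafilter refining the order filter. This is a corner-preserving completely positive contraction. Norm estimates that hold for all large $F$ pass to the limit.

Fix a contraction $a$ over $B(H)$. If $P(a)/\lambda\in F$, then (3) and Lemma 7 give
$$\Psi_{12}(rr^*ac^*c)\approx P\big(rr^*P(P(a)c^*c)\big)\approx P(a).$$
So $E_{12}\approx P$ in cb norm. In particular, both off-diagonal corners of $E^2-E$ are $o(1)$.

We may now apply (5) with $E$ in place of $\Theta$. Put $n=E_{11}(a)-a$. Then $P(nx)\approx0$ for every contraction $x$ over $X$. With $r$ amplified to the size of $n$, (4) and (3) give
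$$\Psi_{11}(rr^*nrr^*)\approx\Psi_{11}\big(P(rr^*nr)r^*\big)\approx\Psi_{11}\big(P(rr^*P(nr))r^*\big)\approx0 .$$
Hence $E_{11}(n)\approx0$. The corner $E_{22}$ is symmetric. ∎

**Proof of Theorem B.** Define a ucp map on $B(H^2\oplus\mathbb C)$ by
$$\Phi\begin{pmatrix}w&*\\ *&t\end{pmatrix}=\big(E(w)+t(1-E(1))\big)\oplus t .$$
Then $\|\Phi^2-\Phi\|_{cb}\le2\|E^2-E\|_{cb}=o(1)$. The map $\Phi$ commutes with $\theta=\operatorname{Ad}\operatorname{diag}(\omega,1,1)$, where $\omega=e^{2\pi i/3}$.

Proposition 6 gives an injective C\*-algebra $B$ on which $\theta$ acts as a \*-automorphism. The eigenspace $Z=\{b\in B:\theta b=\omega b\}$ is a TRO. It is the range of the completely contractive projection $\frac13\sum_{j=0}^2\omega^{-j}\theta^j$, so it is injective.

The $\omega$-eigenspace of $\theta$ in $B(H^2\oplus\mathbb C)$ consists of the blocks $(1,2)$ and $(1,3)$. The map $\Phi$ acts as $E_{12}$ on the first and kills the second. So $Z$ is completely $(1+o(1))$-isomorphic to the range $X'$ of the Riesz idempotent $P'$ of $E_{12}$.

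Since $\|P'-P\|_{cb}=o(1)$, the maps $P:X'\to X$ and $P':X\to X'$ have cb norms at most $1+o(1)$, and their compositions are $o(1)$-close to the identities. We obtain an isomorphism $T:Z\to X$ with $\|T^{\pm1}\|_{cb}\le1+o(1)$. ∎

Any such isomorphism from a TRO onto $X$ satisfies
$$T(ab^*c)\approx P\big(Ta\,(Tb)^*\,Tc\big)\tag{6}$$
for contractions $a,b,c$. This follows by applying (T4) to the ultraproduct of the maps $T$ (compare [20]).

## 5. Banach spaces

### Proof of Theorem A(a)

Embed $X$ in $\ell_\infty(\Gamma)$, and let $P$ be a projection onto $X$ with $\|P\|\le\lambda=1+\varepsilon$.

**Step 1: complex scalars, with error $o(1)$.** Maps into $\ell_\infty(\Gamma)$ have cb norm equal to their norm. So Section 4 applies to $P$ composed with the diagonal expectation of $B(\ell_2(\Gamma))$. We obtain an injective TRO $Z$ and a map $T:Z\to X$ satisfying (6). Hence $ab^*c\approx cb^*a$ on the unit ball of $Z$.

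An irreducible representation of the linking algebra of $Z$ acts on a space $H_1\oplus H_2$. By Kaplansky's density theorem, it maps the ball of $Z$ onto a \*-strongly dense subset of the ball of $B(H_2,H_1)$. If $\dim B(H_2,H_1)>1$, that ball contains matrix units with $\|aa^*c-ca^*a\|=1$, which is impossible.

So $Z$ embeds completely isometrically in some $\ell_\infty(I)$. Being injective, it is contractively complemented there. Hence $Z$ is isometric to some $C(\Omega)$ with $\Omega$ extremally disconnected. We now have $T:C(\Omega)\to X$ with $\|T^{\pm1}\|\le1+o(1)$, and (6) applies to it.

**Step 2: real scalars, with error $o(1)$.** Complexifying a map between subspaces of real sup-norm spaces preserves its norm. So Step 1 gives $T:C(\Omega,\mathbb C)\to X+iX$. Put $Y=T^{-1}X$. For $f,g$ in the ball of $Y$, (6) with $c=1$ gives $f\bar g\approx g\bar f$.

Write $1=f_1+if_2$ with $f_j\in Y$ and $\|f_j\|\le2$. Split $\Omega$ into clopen sets $\Omega_1,\Omega_2$ with $|f_j|\ge1/3$ on $\Omega_j$. Let $v=f_j/|f_j|$ on $\Omega_j$. Then $\operatorname{Im}(\bar vg)\approx0$ on the ball of $Y$.

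So $g\mapsto\operatorname{Re}(\bar vg)$ is almost isometric on $Y$. Its complexification is $o(1)$-close to multiplication by $\bar v$, so it maps onto $C(\Omega,\mathbb R)$.

Over either field we now have $A=C(\Omega)$ and $T_0:A\to X$ with $\|T_0^{\pm1}\|\le1+o(1)$, satisfying (6). It remains to improve $o(1)$ to $O(\varepsilon)$.

**Step 3: the product $[x,y,z]=P(x\bar yz)$ is associative up to $O(\varepsilon)$.** For $s\in\Gamma$, write
$$Pf(s)=\lambda\int\theta_sf\,dm_s .$$
Here $m_s$ is a probability measure on $\beta\Gamma$ with one point adjoined, $|\theta_s|=1$ on $\beta\Gamma$, and functions from $\ell_\infty(\Gamma)$ are extended by zero at the extra point. Put $Qf(s)=\int f\,dm_s$. This is a positive contraction, and $|Pf|\le\lambda Q|f|$.

For $x$ in the ball of $X$, the function $\theta_sx-x(s)$ has mean $O(\varepsilon)$. Its second moment is $v_x(s)$, where
$$v_x=Q|x|^2-(2/\lambda-1)|x|^2\le Q|x|^2-|x|^2+2\varepsilon .$$
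Let $a=x\bar yz$, with $x,y,z$ in the ball. Expanding $\theta_sa=(\theta_sx)\overline{(\theta_sy)}(\theta_sz)$ about $(x(s),y(s),z(s))$ gives
$$|Pa-a|\le C_1(\varepsilon+v_x+v_y+v_z)$$
with $C_1$ absolute.

Let $N=\lfloor1/\varepsilon\rfloor$. For $1\le j\le N$ we have $|Pf|=|P^jf|\le3Q^j|f|$. Telescoping gives $N^{-1}\sum_{j=1}^NQ^jv_x=O(\varepsilon)$. Hence $Pf=O(\varepsilon)$ whenever $|f|\le|Pa-a|$.

Consequently, on the unit ball, each of
$$[[x_1,x_2,x_3],x_4,x_5],\qquad[x_1,[x_2,x_3,x_4],x_5],\qquad[x_1,x_2,[x_3,x_4,x_5]]$$
equals $P(x_1\bar x_2x_3\bar x_4x_5)+O(\varepsilon)$.

Also, $\|3x-|x|^2x\|\le2$ when $\|x\|=1$. Applying $P$ gives
$$(1-2\varepsilon)\|x\|^3\le\|[x,x,x]\|\le(1+\varepsilon)\|x\|^3 .\tag{7}$$

**Step 4: correcting the isomorphism.** We use Johnson's averaging argument [11]. For an isomorphism $T\approx T_0$, put
$$\mu(a,b,c)=T^{-1}[Ta,Tb,Tc],\qquad u=T^{-1}T_0(1),\qquad g(a,c)=\mu(a,u,c)-ac .$$
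Then $u\approx1$ and $\delta=\|g\|=o(1)$. By Step 3,
$$vg(a,c)-g(va,c)+g(v,ac)-g(v,a)c=O(\varepsilon+\delta^2)$$
on the unit ball.

The abelian group of unimodular functions in $A$ has an $A$-linear, $A$-valued invariant mean $\mathfrak m$. To obtain it, take a scalar invariant mean pointwise, and apply a norm-one projection $\ell_\infty(\Omega)\to A$. Such a projection is automatically $A$-linear.

Put $S(a)=\mathfrak m_v(\bar v\,g(v,a))$, so that $\|S\|\le\delta$. Multiplying the last display by $\bar v$ and averaging gives
$$g(a,c)=aS(c)-S(ac)+S(a)c+O(\varepsilon+\delta^2).$$
This holds first for unimodular $a$, and then on the ball by convexity.

Replacing $T$ by $T(1-S)$ thus replaces $\delta$ by $O(\varepsilon+\delta^2)$. The defect at least halves at each step until it is $O(\varepsilon)$. After finitely many steps we have $T\approx T_0$ and $\mu(a,u,c)=ac+O(\varepsilon)$.

**Step 5: identifying the norm.** Put $j(b)=\mu(1,b,1)$. By Steps 3 and 4, and the symmetry of $\mu$ in its outer variables, the following hold on the ball up to $O(\varepsilon)$:
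$$\mu(a,b,c)=\mu(\mu(a,u,1),b,c)=a\,\mu(1,b,c)=a\,j(b)\,c,$$
$$j(bc)=\mu(1,\mu(b,u,c),1)=\mu(\mu(1,b,u),c,1)=j(b)\,u\,j(c).$$
So $\phi(b)=uj(b)$ is conjugate-linear and multiplicative up to $O(\varepsilon)$. By (6), $\phi(b)\approx\bar b$.

It follows that $\phi(1)=1+O(\varepsilon)$. If $b$ takes only the values $\pm1$, then $\phi(b)^2=1+O(\varepsilon)$, so $\phi(b)=b+O(\varepsilon)$. The closed convex hull of these functions is the real unit ball. Hence $\phi(b)=\bar b+O(\varepsilon)$ on the whole ball.

Put $a'=u^{-1}|a|^2a$ and $n(a)=\||u|^{-1/2}a\|_\infty$. We have shown that $\mu(a,a,a)=a'+O(\varepsilon)\|a\|^3$. Also $n(a')=n(a)^3$.

By (7), the bounded function $f(a)=\log(\|Ta\|/n(a))$ on $A\setminus\{0\}$ satisfies $f(a')=3f(a)+O(\varepsilon)$. Taking suprema of absolute values gives $f=O(\varepsilon)$. Since $(A,n)$ is isometric to $C(\Omega)$, part (a) follows. ∎

### Proof of Theorem A(b)

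By (a), there are $B=C(\Omega)$ and $T:B\to E^*$ with $\|T^{\pm1}\|\le1+O(\varepsilon)$. Let $\tilde T:B^{**}\to E^*$ be its weak\*-continuous extension. Then $Q=T^{-1}\tilde T$ is a projection onto $B$ with weak\*-closed kernel and norm $1+O(\varepsilon)$. In the real case, complexify it.

For $s\in\Omega$, the functional $w\mapsto Qw(s)$ is a measure on the spectrum of $B^{**}$. It has norm $1+O(\varepsilon)$ and pushes forward to the point mass at $s$. So its variation off the fibre over $s$ is $O(\varepsilon)$. This gives
$$Q(awb)=aQ(w)b+O(\varepsilon)$$
for contractions $a,b$ over $B$ and $w$ over $B^{**}$.

By Lemma 2, $\sigma$ identifies $B$ with a commutative von Neumann algebra, or with its real part. Thus $B=L_1(\nu)^*$. The map $\tilde T\sigma=T+O(\varepsilon)$ is a weak\*-continuous isomorphism onto $E^*$. Its preadjoint proves (b). ∎

### Proof of Theorem A(c)

The case $p=2$ is classical [17], so let $p\ne2$. Bounds may now depend on $p$. The reduction to $L_1$ is Alspach's idea [1]; we give a complete argument. We use two further theorems.

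* (Schechtman; see [9, Theorem 3.8].) For $1\le q<\infty$, a $(1+t)$-isometric embedding of $\ell_q^n$ into an $L_q$-space is within $\varpi_q(t)$ in operator norm of an isometric embedding. Here $\varpi_q(t)\to0$ as $t\to0$, independently of $n$.
* (Komlós [14].) A bounded sequence in $L_1[0,1]$ has a subsequence all of whose subsequences are Cesàro convergent almost everywhere to one limit.

For $q\ne2$, isometric embeddings preserve disjointness of supports.

Let $X$ be a separable real $\mathcal L_{p,1+\varepsilon}$ space. It embeds in $L_p[0,1]$ with distortion $1+\varepsilon$ [17]. So assume $X=\overline{\bigcup F_n}\subset L_p[0,1]$, where the $F_n$ increase and are $(1+o(1))$-isomorphic to finite-dimensional $\ell_p$-spaces. By Schechtman's theorem, there are spaces $F_n'$, spanned by disjointly supported functions, whose unit balls are $o(1)$-close to those of $F_n$ in Hausdorff distance.

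The Mazur map $Mf=|f|^{p-1}f$ from $L_p$ to $L_1$ and its inverse are uniformly continuous on bounded sets. The set $G_n=M(F_n')$ is again a linear span of disjointly supported functions. Let $R_n$ be a contractive projection of $L_1$ onto $G_n$, and put $S=M(B_X)$, where $B_X$ is the unit ball.

Each $B_{G_n}$ lies within $o(1)$ of $S$. Each point of $S$ is within $o(1)$ of $B_{G_n}$ for all large $n$. Hence $\operatorname{conv}S$ lies within $o(1)$ of $S$.

Apply Komlós's theorem diagonally on a countable dense set. After passing to a subsequence, the means $A_ng=n^{-1}\sum_{j\le n}R_jg$ converge in measure for every $g\in L_1$. By Fatou's lemma, the limit $R$ is a linear contraction, and $Rs\approx s$ for $s\in S$.

Let $\|g\|_1\le1$. The functions $M^{-1}A_ng$ lie within $o(1)$ of $B_X$. They converge in measure to $M^{-1}Rg$, hence weakly, since $p>1$. Closed neighbourhoods of $B_X$ of fixed radius are weakly closed. So $Rg$ lies within $o(1)$ of $S$.

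Thus $\|R^2-R\|=o(1)$. The Riesz idempotent $R'$ has norm $1+o(1)$, and the ball of its range $E$ is $o(1)$-close to $S$. By (b), there is an isomorphism $U:E\to L_1(\nu)$ with $\|U^{\pm1}\|\le1+o(1)$.

Put $\tau=M^{-1}UR'M$. On $B_X$ we have $\|\tau x\|\approx\|x\|$, and $\tau(B_X)$ is $o(1)$-dense in the ball of $L_p(\nu)$. It remains to replace $\tau$ by a linear map.

By Schechtman's theorem, $UR'|_{G_n}$ is $o(1)$-close to a linear isometry $k_n$. Since $k_n$ preserves disjointness, $T_n=M^{-1}k_nM$ is a *linear* isometry on $F_n'$.

Let $\Pi_n$ be a contractive projection onto $F_n'$. Let $T$ be the pointwise weak limit of $T_n\Pi_n|_X$ along a free ultrafilter. For $x\in B_X$ and large $n$ we have $T_n\Pi_nx\approx\tau x$, so $Tx\approx\tau x$.

Thus $T$ is almost isometric. Since $T(B_X)$ is $o(1)$-dense in the ball of $L_p(\nu)$, it is also onto. ∎
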